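\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def \A{\mathcal A}
\def \H{\mathcal H}
\def \cR{\mathcal R}
\def \cZ{\mathcal Z}
\def \fA{\mathfrak A}
\def \C{\mathbb C}
\def \R{\mathbb R}
\def \Z{\mathbb Z}
\def \Tr{{\rm Tr}}
\def \Hom{{\rm Hom}}
\def \End{{\rm End}}
\def \Ad{{\rm Ad}}
\def \id{{\rm id}}
\def \la{\langle}
\def \ra{\rangle}
\def \vp{\varphi}
\def \br{\bar\rho}

\begin{document}

\title[The Kac--Wakimoto formula for conformal nets]{Cyclic coverings and the Kac--Wakimoto formula for arbitrary conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Kac--Wakimoto formula for every representation $\rho$ of every diffeomorphism covariant conformal net: as $\beta\to 0$, the ratio of $\Tr\, e^{-\beta L_0^\rho}$ to the vacuum character tends to the statistical dimension $d(\rho)$, whether this is finite or infinite. We also show that the ratio is at most $d(\rho)$ for every $\beta>0$. No rationality, modularity or strong additivity is assumed. In particular, sectors of finite index satisfy the trace class condition, and the Jones index of a conformal subnet is a limit of ratios of characters. The main tool is the $k$-fold covering that underlies cyclic-twisted modules, taken in the limit $k\to\infty$.
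\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a conformal net on the circle, and let $\rho$ be a representation of $\A$. The size of $\rho$ can be measured by its statistical dimension $d(\rho)\in[1,\infty]$, which is the square root of a Jones index. It can also be measured by comparing the character $Z_\rho(\beta)=\Tr\, e^{-\beta L_0^\rho}$ with the vacuum character $Z(\beta)$. The {\it Kac--Wakimoto formula} asserts that the two measurements agree:
\begin{equation}\label{KW}
\lim_{\beta\to0^+}\frac{Z_\rho(\beta)}{Z(\beta)}=d(\rho).
\end{equation}
The left side was studied for affine Lie algebras in \cite{KW}, and for vertex operator algebras, under the name quantum dimension, in \cite{DJX}. Formula (\ref{KW}) has long been expected to hold in general; see \cite{Re}, \cite{Lo1}, \cite{KL}. Longo \cite{Lo1} proved an analogue in which rotations are replaced by dilations. Kawahigashi and Longo \cite{KL} treated (\ref{KW}) for nets whose characters are modular, and proved a further local analogue using coverings of the circle.

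Our main result is that (\ref{KW}) holds for {\it every} representation of {\it every} conformal net, including the case $d(\rho)=\infty$. We also prove that
\begin{equation}\label{upper}
Z_\rho(\beta)\le d(\rho)\,Z(\beta)\qquad\mbox{for all $\beta>0$}.
\end{equation}

To our knowledge, the earlier proofs of (\ref{KW}) rely either on modular transformations or on explicit knowledge of the characters and of the index. The widest class covered in this way consists of the nets of unitary strongly rational vertex operator algebras, where one can combine \cite{DJX} with the recent equivalence of categories in \cite{OA}. For a general net, even the finiteness of $Z(\beta)$ is a recent theorem of Henriques and Tener \cite{HT2}. We use that theorem throughout. It was also used by Xu \cite{Xu} to study the global index by means of mutual information.

Morinelli, Tanimoto and Weiner \cite[Section 7]{MTW} expected the trace class condition to be automatic in all irreducible sectors. Inequality (\ref{upper}) confirms this for sectors of finite index. We do not decide it for irreducible sectors of infinite index. In the other direction, (\ref{KW}) gives a criterion for finiteness of the index which involves characters only; see Corollary \ref{subnet-cor}.

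Next we describe where the method comes from. Barron, Dong and Mason \cite{BDM} used the change of variable $x\mapsto x^{1/k}$ to turn a module for a vertex operator algebra $V$ into a $(1\;2\;\cdots\;k)$-twisted $V^{\otimes k}$-module. Barron and Vander Werf \cite{BV} carried this out for superalgebras and even $k$, starting from parity-twisted modules, and Longo and Xu \cite{LX} gave the construction for nets. The fields of a single tensor factor satisfy local relations that do not depend on $k$, while the graded dimension changes by $q\mapsto q^{1/k}$; see \cite[Section 6]{BV}. We read this as follows: the limit $\beta=1/k\to0$ is a limit at {\it fixed} temperature on a covering circle of growing length, and on this circle $\rho$ is a {\it fixed} local defect. The limit is a thermal state on the real line, and we compare $Z_\rho/Z$ with a dimension function attached to that state.

Several other ideas are borrowed. The dimension function is a center-valued form of the holomorphic dimension of Longo \cite{Lo2}; for thermal states of nets see also \cite{CLTW}. The relation between characters and modular operators is due to Buchholz, D'Antoni and Longo \cite{BDL}. Weights were attached to sectors of infinite index in \cite{BCL}. Lemma \ref{BD} rests on the Beurling--Deny inequality for standard forms (cf.\ \cite{Ci}), Lemma \ref{fatou} on the quantum form of Jarzynski's identity \cite{Ja}, and Lemma \ref{statistics} on the statistics parameter of \cite{DHR}.

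In Section \ref{defs}, we fix notation and state the results that we quote. In Section \ref{cone}, we study $e^{-sL_0}$ as a positive map, prove (\ref{upper}), and obtain two estimates needed for the limit. In Section \ref{cover}, we set up the coverings and construct the limiting state. In Section \ref{finite}, we construct the dimension function and prove (\ref{KW}) for finite index. In Section \ref{infinite}, we prove it in general and give some consequences.

\section{Conformal nets, their representations and some of their properties}\label{defs}

Inner products are linear in the second variable. If $A$ is self-adjoint and bounded below, then $\la\eta,A\eta\ra$ denotes its closed form, with the value $+\infty$ off the form domain. We write $\omega_\eta=\la\eta,\cdot\,\eta\ra$.

\subsection{Conformal nets}

Let $S^1=\R/2\pi\Z$, with coordinate $\theta$. We identify $S^1\setminus\{\pi\}$ with the real line by $x=\tan(\theta/2)$, and call the omitted point $\infty$. Let $I_+$ be the interval $0<\theta<\pi$, that is, $x>0$. Let $j$ be the reflection $\theta\mapsto-\theta$. We use three M\"obius flows: the translations $\tau_t(x)=x+t$, generated by $(1+\cos\theta)\partial_\theta$; the dilations $\Lambda_r(x)=e^rx$; and the flow $\delta_s$ of $\cos\theta\,\partial_\theta$. For $s>0$, the map $\delta_s$ contracts $I_+$ towards $\theta=\pi/2$. Also $j\delta_sj=\delta_{-s}$.

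By a {\it conformal net} we mean an irreducible, local, diffeomorphism covariant net $I\mapsto\A(I)$ of von Neumann algebras on a separable Hilbert space $\H\ne\C$, as in \cite{CKLW}. Let $\Omega$ be the vacuum vector, $\omega=\omega_\Omega$, and $c$ the central charge. A diffeomorphism $\gamma$ is implemented by $U(\gamma)$, and we also write $\gamma$ for $\Ad\,U(\gamma)$.

We use the following standard facts (see \cite{GL}, \cite{CKLW}). Haag duality $\A(I)'=\A(I')$ holds, the $\A(I)$ are factors, and $\Omega$ is cyclic and separating for each of them. The algebras of the intervals containing a given point have trivial intersection. Put
\[M=\A(I_+),\]
and let $\Delta$ and $J$ be the modular operator and conjugation of $(M,\Omega)$. Then $\Delta^{it}=U(\Lambda_{-2\pi t})$, $J\A(I)J=\A(jI)$, and $JU(\gamma)J=U(j\gamma j)$ up to a phase. We also use two deeper results.

\begin{thm}\label{quoted}
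(1) {\rm (\cite{MTW})} The split property holds: if $I\Subset K$, there is a type I factor between $\A(I)$ and $\A(K)$.

(2) {\rm (\cite{HT2})} $Z(\beta)=\Tr\,e^{-\beta L_0}$ is finite for every $\beta>0$.
\end{thm}

\subsection{Representations}

A {\it representation} $\rho$ is a compatible family of normal unital representations of the $\A(I)$ on a nonzero separable Hilbert space. Up to equivalence, we may assume that it is {\it localized} in any given interval $I$, meaning that it acts on $\H$ and is the identity on $\A(I')$. If $I$ is a bounded interval of $\R$, then $\rho$ gives an endomorphism of the $C^*$-algebra $\fA$ generated by the $\A(K)$ with $K\subset\R$ bounded. Composition makes these representations into a $C^*$-tensor category with a unitary braiding $\varepsilon$. Intertwiners always refer to the whole circle; they belong to local algebras by Haag duality.

The dimension $d(\rho)$ is the square root of the minimal index of $\rho(\A(I))\subset\A(I)$. It is additive, and it is finite exactly when $\rho$ has a dual. In that case it is the categorical dimension, and the dual is $\br=\Ad J\circ\rho\circ\Ad J$; see \cite{GL}. We use the notation $\br$ also when $d(\rho)=\infty$.

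View $U$ as a representation of the central extension of the universal cover of ${\rm Diff}_+(S^1)$. Every $\rho$ is covariant under a unique representation $U_\rho$ of this group with $U_\rho(\gamma)=\rho(U(\gamma))$ for $\gamma$ supported in an interval \cite{DFK}, \cite{He}. It commutes with intertwiners and has positive energy \cite{We}. Its generators $T_\rho(f)$, for vector fields $f\partial_\theta$, form a representation of the Virasoro algebra with linear energy bounds \cite{Ca}, \cite{Ze}. They are essentially self-adjoint on the smooth vectors of $L_0^\rho=T_\rho(1)$. On these vectors,
\[T_\rho(f)=\frac1{2\pi}\int f(\theta)\,\Theta_\rho(\theta)\,d\theta,\qquad \Theta_\rho(0)=\sum_{n\in\Z}L^\rho_n,\]
where the $\Theta_\rho(\theta)$ are sesquilinear forms, bounded uniformly in $\theta$ by a power of $1+L_0^\rho$. A M\"obius transformation $\gamma$ sends $\Theta_\rho(\theta)$ to $\gamma'(\theta)^2\Theta_\rho(\gamma\theta)$, and a general diffeomorphism adds a scalar Schwarzian term. We drop the index $\rho$ for the vacuum representation. Since $L_0^{\br}=JL_0^\rho J$, we have $Z_{\br}=Z_\rho$.

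Let $\mathcal S$ be the set of squares of smooth real functions on $S^1$. By the energy inequality of Fewster and Hollands \cite{FH},
\begin{equation}\label{QEI}
T_\rho(f)\ge-q(f),\qquad q(f)=\frac{c}{12\pi}\int (u')^2\,d\theta,\qquad\mbox{for $f=u^2\in\mathcal S$}.
\end{equation}

For $\rho$ acting on $\H$, put $z_\rho(\gamma)=U_\rho(\gamma)U(\gamma)^*$.

\begin{lem}\label{cocycle}
Let $\rho$ be localized in $I$, and let $(\gamma_t)$ be the flow of a vector field $X$. Suppose that $\gamma_{t'}(I)\Subset K$ for all $t'$ between $0$ and $t$, where $K$ is an interval. Then $z_\rho(\gamma_t)$ lies in $\A(K)$ and depends only on $X|_K$. For any representation $\pi$,
\begin{equation}\label{product}
U_{\pi\rho}(\gamma_t)=\pi(z_\rho(\gamma_t))\,U_\pi(\gamma_t).
\end{equation}
\end{lem}

\begin{proof}
Cut off $X$ to a field supported in $K$ that equals $X$ near all the $\gamma_{t'}(\bar I)$, and let $\gamma^0$ be its flow. Then $\gamma_t=\gamma_t^0\gamma^1$ with $\gamma^1$ supported in $I'$. Thus $U_\rho(\gamma^1)=U(\gamma^1)$ and $U_{\pi\rho}(\gamma^1)=U_\pi(\gamma^1)$. Hence $z_\rho(\gamma_t)=\rho(U(\gamma^0_t))U(\gamma^0_t)^*$, and the assertions follow.
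\end{proof}

\subsection{Weights and relative modular operators}\label{weights}

We refer to \cite{Ta} for the following facts. Let $N$ be a von Neumann algebra with a cyclic and separating vector $\xi$, and modular objects $\Delta_\xi$, $J_\xi$. Let $(w_t)$ be a strongly continuous unitary cocycle for the modular group. By Connes' theorem, there is a unique normal faithful semifinite weight $\psi$ with $(D\psi:D\omega_\xi)_t=w_t$. The positive operator $\nabla$ defined by $\nabla^{it}=w_t\Delta_\xi^{it}$ satisfies
\begin{equation}\label{spatial}
\psi(aa^*)=\|\nabla^{1/2}a\xi\|^2\in[0,\infty]\qquad(a\in N).
\end{equation}
The set $\mathfrak n$ of those $a$ for which this is finite is a weakly dense right ideal, and $a^*\mapsto J_\xi\nabla^{1/2}a\xi$ is the GNS map of $\psi$. In particular $\nabla^{1/2}\mathfrak n\xi$ is dense, and $\nabla^{1/2}by\xi=J_\xi y^*J_\xi\nabla^{1/2}b\xi$ for $b\in\mathfrak n$, $y\in N$. Pairing with the vectors $y\xi$ then gives
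\begin{equation}\label{flip}
a^*\nabla^{1/2}b\xi=J_\xi\, b^*\nabla^{1/2}a\xi\qquad(a,b\in\mathfrak n).
\end{equation}

Now let $\rho$ be localized in $I\Subset I_+$. Apply this to $(M,\Omega)$ and $w_t=z_\rho(\Lambda_{-2\pi t})$. Denote the weight by $\omega_\rho$ and the operator by $\Delta_\rho$, so that $\Delta_\rho^{it}=U_\rho(\Lambda_{-2\pi t})$. The identity of \cite[Section 3]{BDL}, valid in every positive energy representation of the universal cover of the M\"obius group, is the first of the following inclusions. The second follows from the first and its adjoint. For $s\ge0$,
\begin{equation}\label{BDL}
e^{-sL_0^\rho}\Delta_\rho^{1/4}\subset\Delta_\rho^{1/4}U_\rho(\delta_s),\qquad
U_\rho(\delta_{-s})\Delta_\rho^{1/2}\subset\Delta_\rho^{1/2}U_\rho(\delta_s).
\end{equation}
Finally, suppose that $\rho$ is irreducible with $d(\rho)<\infty$. Let $E:M\to\rho(M)$ be the conditional expectation, of index $d(\rho)^2$, and let $\Phi=\rho^{-1}E$. Longo's theorem \cite{Lo1} states that
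\begin{equation}\label{Longo}
\omega_\rho=d(\rho)\,\omega\circ\Phi .
\end{equation}

\section{The operator $e^{-sL_0}$ as a positive map}\label{cone}

In this section we prove (\ref{upper}). We then bound the mean energy of the Gibbs states, and show that a bound on the local energy gives compactness.

Let $N$ be a von Neumann algebra, with Haagerup spaces $L^p(N)$ \cite{Te}, and let $h_0,h_1\in L^1(N)_+$ be faithful. Call a normal functional $f$ {\it square integrable for $(h_1,h_0)$} if
\[f(m)=\la\hat f,h_1^{1/4}mh_0^{1/4}\ra\qquad(m\in N)\]
for some $\hat f\in L^2(N)$, which is then unique. If $h_0=h_1$, then $f\ge0$ exactly when $\hat f$ is in the self-dual cone $L^2(N)_+$. In particular,
\begin{equation}\label{selfdual}
\la\hat f,\hat g\ra\ge0\qquad\mbox{if $f,g\ge0$ are square integrable for $(h_0,h_0)$}.
\end{equation}

\begin{lem}\label{CS}
For $i=0,1$, let $F_i\ge0$ be square integrable for $(h_i,h_i)$. Suppose that $f$ is normal and $|f(x^*y)|^2\le F_1(x^*x)F_0(y^*y)$ for all $x,y\in N$. Then $f$ is square integrable for $(h_1,h_0)$, and $\|\hat f\|^2\le\|\hat F_0\|\,\|\hat F_1\|$.
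\end{lem}

\begin{proof}
We have $F_i=\omega_{\zeta_i}$ for $\zeta_i=h_i^{1/4}\hat F_i^{1/2}\in L^2(N)$. The form $(x\zeta_1,y\zeta_0)\mapsto f(x^*y)$ is contractive and $N$-invariant. It is therefore given by right multiplication by a contraction $v\in N$, so that $f(m)=\la\zeta_1,m\zeta_0v\ra$. Thus $\hat f=\hat F_1^{1/2}v^*\hat F_0^{1/2}$, and H\"older's inequality gives the bound.
\end{proof}

We apply this to $N=M\bar\otimes M'$, for which $L^2(N)=\H\otimes\H$. Let $\xi_0,\xi_1$ be cyclic vectors in the natural cone of $M$, and let $h_i$ correspond to $\xi_i\otimes\xi_i$. Let $\nabla$ be the modular operator of $\xi_1$ relative to $\xi_0$. Then $f$ is square integrable for $(h_1,h_0)$ exactly when
\begin{equation}\label{kernel}
f(a\otimes JbJ)=\la\nabla^{1/4}b\xi_0,A\nabla^{1/4}a\xi_0\ra\qquad(a,b\in M)
\end{equation}
for a Hilbert--Schmidt operator $A$. We call $A$ the {\it kernel} of $f$. The map $\hat f\mapsto A$ is antiunitary.

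Fix $s>0$. By the split property, $\Pi(a\otimes b')=\delta_s(a)b'$ defines a normal representation of $N$ on $\H$. Let $h_0$ correspond to $\Omega\otimes\Omega$, and put $F_0=\omega\circ\Pi$. By (\ref{BDL}),
\[F_0(a\otimes JbJ)=\la\Delta^{1/2}b\Omega,U(\delta_s)a\Omega\ra=\la\Delta^{1/4}b\Omega,e^{-sL_0}\Delta^{1/4}a\Omega\ra .\]
So $F_0$ has kernel $e^{-sL_0}$, and $\|\hat F_0\|^2=Z(2s)$.

\begin{thm}\label{upper-thm}
For every representation $\rho$ and every $\beta>0$, we have $Z_\rho(\beta)\le d(\rho)Z(\beta)$.
\end{thm}

\begin{proof}
We may assume that $d=d(\rho)$ is finite, and that $\rho$ is irreducible and localized in $I\Subset I_+$. Put $s=\beta/2$. Let $\xi$ be the vector in the natural cone representing $\omega_\rho$, and let $h_1$ correspond to $\xi\otimes\xi$. Put $z=z_\rho(\delta_s)\in M$, and define
\[f=\la z^*\xi,\Pi(\cdot)\Omega\ra,\qquad F_1=\omega_{z^*\xi}\circ\Pi,\qquad G=F_1\circ(E\otimes\id).\]
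Since $Jb^*J\xi=\Delta_\rho^{1/2}b\Omega$, equation (\ref{BDL}) gives
\begin{equation}\label{f-kernel}
f(a\otimes JbJ)=\la\Delta_\rho^{1/2}b\Omega,U_\rho(\delta_s)a\Omega\ra=\la\Delta_\rho^{1/4}b\Omega,e^{-sL_0^\rho}\Delta_\rho^{1/4}a\Omega\ra .
\end{equation}

We next compute the kernel of $G$ for $(h_1,h_1)$. By (\ref{Longo}), the formula $Wa\Omega=d^{-1/2}\rho(a)\xi$ defines an isometry, with $W^*a\xi=d^{1/2}\Phi(a)\Omega$ and $WW^*a\xi=E(a)\xi$. As $\omega_\rho$ is $E$-invariant, $W$ commutes with $J$ and intertwines $\Delta$ with $\Delta_\xi$. By covariance, $z\delta_s(\rho(a))z^*=\rho(\delta_s(a))$. Therefore
\begin{eqnarray*}
G(a\otimes JbJ)&=&\la Jb^*\xi,\rho(\delta_s\Phi(a))\xi\ra\ =\ d\,\la J\Phi(b)^*\Omega,U(\delta_s)\Phi(a)\Omega\ra\\
&=&\la\Delta_\xi^{1/4}b\xi,We^{-sL_0}W^*\Delta_\xi^{1/4}a\xi\ra .
\end{eqnarray*}
Thus $G$ has kernel $B=We^{-sL_0}W^*$, and $\|\hat G\|^2=Z(\beta)$.

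The Pimsner--Popa inequality for $E\otimes\id$ gives $F_1\le d^2G$. By Lemma \ref{CS}, $F_1$ is square integrable for $(h_1,h_1)$. If $A$ is its kernel, then $B=AWW^*$ by the definition of $G$. Hence $\la\hat F_1,\hat G\ra=\|\hat G\|^2$. Applying (\ref{selfdual}) to $F_1$ and $d^2G-F_1$, we obtain $\|\hat F_1\|^2\le d^2Z(\beta)$.

By the Cauchy--Schwarz inequality, Lemma \ref{CS} applies to $f$, $F_0$ and $F_1$. By (\ref{f-kernel}), the kernel of $f$ is $e^{-sL_0^\rho}$. So $Z_\rho(\beta)=\|\hat f\|^2\le\|\hat F_0\|\|\hat F_1\|\le d\,Z(\beta)$.
\end{proof}

The next lemma is a crude form of the growth predicted by Cardy's formula.

\begin{lem}\label{energy}
There is a constant $C$ such that $\Tr(L_0e^{-\beta L_0})\le C\beta^{-2}Z(\beta)$ for $0<\beta\le1$.
\end{lem}

\begin{proof}
Write $\Theta=\Theta(0)$. Let $M_0\subset M$ be the weakly dense $*$-algebra of those elements that are localized in some $K\Subset I_+$ and are norm-smooth for the M\"obius group. We first show that
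\begin{equation}\label{sign}
\la\Delta^{1/2}b\Omega,\Theta\,a\Omega\ra=-\la\Delta^{1/4}b\Omega,\Theta\,\Delta^{1/4}a\Omega\ra\qquad(a,b\in M_0).
\end{equation}
For each $n$, there are entire functions $c_i$ and elements $X_i$ of the enveloping algebra of $\mathfrak{sl}_2$ with $L_0^n\Delta^{it}a\Omega=\Delta^{it}\sum_ic_i(it)X_ia\Omega$. The sum is finite, and $X_ia\Omega\in M\Omega$. Pair this identity with smooth vectors and continue it analytically. We find that $w\mapsto\Delta^wa\Omega$ is continuous on the strip $0\le{\rm Re}\,w\le1/2$, and holomorphic inside it, as a map into the smooth vectors. The same then holds for the scalar function $g(w)=\la\Delta^{1/2-\bar w}b\Omega,\Theta\Delta^wa\Omega\ra$. Since the dilations fix $\theta=0$, covariance gives $g(it)=e^{4\pi t}g(0)$. Hence $g(1/4)=-g(0)$, which is (\ref{sign}).

Put $s=\beta/2$. Fix a nonzero real $\chi_0\in C_c^\infty(0,1)$, and let $\chi(r)=\chi_0(r/s)^2$. We have $\partial_r\delta_r(0)=\delta_r'(0)=1/\cosh r$. Therefore
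\[\int\chi(r)\,U(\delta_r)\Theta U(\delta_r)^*\,dr=T(f),\qquad\mbox{where}\quad f(\delta_r(0))=\frac{2\pi\chi(r)}{\cosh r}.\]
The function $f\in\mathcal S$ is supported in the gap between $I_+'$ and $\delta_s(I_+)$, and $q=q(f)=O(1/s)$. By (\ref{QEI}) and locality, $F=\la(T(f)+q)\Omega,\Pi(\cdot)\Omega\ra$ is a positive normal functional on $N$. For $a,b\in M_0$, equations (\ref{BDL}) and (\ref{sign}) give
\begin{eqnarray*}
\lefteqn{F(a\otimes JbJ)-qF_0(a\otimes JbJ)\ =\ \int\chi(r)\la\Delta^{1/2}\delta_r(b)\Omega,\Theta\,\delta_{s-r}(a)\Omega\ra\,dr}\\
&&\qquad\qquad=\ -\int\chi(r)\la e^{-rL_0}\Delta^{1/4}b\Omega,\Theta\,e^{-(s-r)L_0}\Delta^{1/4}a\Omega\ra\,dr .
\end{eqnarray*}
The operator $A=qe^{-sL_0}-\int\chi(r)e^{-rL_0}\Theta e^{-(s-r)L_0}dr$ is Hilbert--Schmidt by Theorem \ref{quoted}(2). By density of $M_0$, it is the kernel of $F$. Now (\ref{selfdual}) gives
\[0\le\Tr(e^{-sL_0}A)=qZ(\beta)-s\,\Tr(L_0e^{-\beta L_0})\int\chi_0^2 ,\]
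and the lemma follows.
\end{proof}

For $\eta\in\H$, let $\eta^\natural$ be the vector in the natural cone of $M$ with $\omega_{\eta^\natural}=\omega_\eta$ on $M$. Consider partitions of unity
\begin{equation}\label{partition}
1=g+g_++g_-,\qquad g,g_\pm\in\mathcal S,
\end{equation}
in which $g$ is even and supported near $\{0,\pi\}$, $g_+$ is supported in $I_+$, and $g_-=g_+\circ j$. The support of $g$ can be taken as close to $\{0,\pi\}$ as we like.

\begin{lem}\label{BD}
Let $\rho$ be localized in $I\Subset I_+$, with $\bar I$ disjoint from the support of $g$. Then for every unit vector $\eta\in\H$,
\[\la\eta^\natural,L_0^{\rho\br}\eta^\natural\ra\le2\la\eta,T_\rho(g)\eta\ra+2\la\eta,T_\rho(g_+)\eta\ra+q(g).\]
\end{lem}

\begin{proof}
Identify $\H$ with $L^2(M)$, so that $\Omega=h^{1/2}$ and $J\eta=\eta^*$. Call an operator $S$ completely positive if $S\otimes\id$ preserves the cone of $L^2(M\otimes M_n(\C))$ for all $n$. By (\ref{BDL}), $e^{-sL_0}$ sends $h^{1/4}ah^{1/4}$ to $h^{1/4}\delta_s(a)h^{1/4}$, so it is completely positive.

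For $\epsilon>0$, the function $g+\epsilon$ is even and strictly positive. Hence $T(g+\epsilon)=U(\gamma)(\lambda L_0+\lambda')U(\gamma)^*$, with $\lambda>0$, $\lambda'\in\R$, and $\gamma$ an odd diffeomorphism. The unitary $U(\gamma)$ normalizes $M$ and commutes with $J$ up to a phase. It is thus a scalar multiple of the standard implementation of an automorphism of $M$. So $e^{-tT(g+\epsilon)}$ is completely positive. As $\epsilon\to0$, we have $T(g+\epsilon)\to T(g)$ on a core, with the uniform lower bound $-q(g)$. It follows that the self-adjoint contraction $S_t=e^{-t(T(g)+q(g))}$ is completely positive. It commutes with $J$.

We have $\eta^\natural=|\eta^*|$, and the two matrices
\[\begin{pmatrix}|\eta^*|&\pm\eta\\ \pm\eta^*&|\eta|\end{pmatrix}\]
are positive. Apply $S_t\otimes\id$ to one of them and pair with the other. This gives
\[2\la\eta,S_t\eta\ra\le\la\eta^\natural,S_t\eta^\natural\ra+\la|\eta|,S_t|\eta|\ra\le\la\eta^\natural,S_t\eta^\natural\ra+1 .\]
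Thus $\la\eta^\natural,(1-S_t)\eta^\natural\ra\le2\la\eta,(1-S_t)\eta\ra$. Dividing by $t$ and letting $t\to0$, we get
\[\la\eta^\natural,T(g)\eta^\natural\ra\le2\la\eta,T(g)\eta\ra+q(g).\]

By localization, $T_{\rho\br}(g)=T_\rho(g)=T(g)$, $T_{\rho\br}(g_+)=T_\rho(g_+)$ and $T_{\rho\br}(g_-)=JT_\rho(g_+)J$. The form sum of these three operators extends the restriction of $L_0^{\rho\br}$ to its smooth vectors, so it equals $L_0^{\rho\br}$. Since $T_\rho(g_+)$ is affiliated with $M$ and $J\eta^\natural=\eta^\natural$, each of the last two has expectation $\la\eta,T_\rho(g_+)\eta\ra$ in $\eta^\natural$. Adding the three terms proves the lemma.
\end{proof}

\begin{cor}\label{compact}
Let $K\Subset\tilde K$ be intervals. Consider a family of normal states of $B(\H)$ on which the expectation of $T(f)$ is bounded, for each $f\in\mathcal S$ supported in $\tilde K$. Then the restrictions of these states to $\A(K)$ form a norm-precompact set.
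\end{cor}

\begin{proof}
By M\"obius covariance we may take $K=I_+$. Choose (\ref{partition}) with $g$ supported in $\tilde K$. A state $\sum p_n\omega_{\eta_n}$ agrees on $M$ with $\sum p_n\omega_{\eta_n^\natural}$. By Lemma \ref{BD} with $\rho=\id$, the expectation of $L_0$ in the latter states is bounded over the family. Since $L_0$ has compact resolvent, their density matrices form a precompact set in the trace norm.
\end{proof}

\section{The setting of $k$-fold coverings and the states $\vp_k$}\label{cover}

From now on, representations are localized in bounded intervals of $\R$. We put
\[u_t^\rho=z_\rho(\tau_t)\in\fA .\]
These unitaries satisfy
\begin{equation}\label{u-rules}
u^\rho_{s+t}=u^\rho_s\tau_s(u^\rho_t),\qquad u_t^\rho\,\tau_t(\rho(a))\,u_t^{\rho*}=\rho(\tau_t(a)),\qquad u_t^{\rho\sigma}=\rho(u_t^\sigma)u_t^\rho .
\end{equation}

For real $k\ge1$, let $p_k:\R\to S^1$ be the covering $x\mapsto\theta=x/k$. Choose a diffeomorphism $\gamma_k$ of $S^1$ that agrees with $p_k$ near $[-k,k]\subset\R$. Define
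\[\kappa_k(a)=U(\gamma_k)aU(\gamma_k)^*,\qquad H_k=\frac1kL_0,\qquad \vp_k(a)=\frac{\Tr(e^{-H_k}\kappa_k(a))}{Z(1/k)}\]
for $a\in\A((-k,k))$.

\begin{rem}{\em
For integral $k$, the map $p_k$ is the $k$-th root of $p_1$. Thus $\kappa_k$ describes one tensor factor in the $(1\;2\;\cdots\;k)$-twisted sector of $\A^{\otimes k}$ constructed in \cite{LX}. It corresponds to the operators $Y(\Delta_k(x)u,x^{1/k})$ of \cite{BDM} and \cite{BV}. Up to the constant $(k^2-1)c/24k$, the operator $H_k$ is their twisted Hamiltonian $L^g(0)$. We only use one sheet of the covering, so $k$ need not be an integer.
}\end{rem}

The next lemma says that neither the local dynamics nor the cocycle of a representation depends on $k$.

\begin{lem}\label{transfer}
Let $I$ be a bounded interval, and suppose that $I\Subset(-k,k)$ and $I+t\Subset(-k,k)$.

(1) For $a\in\A(I)$, we have $\kappa_k(\tau_t(a))=e^{itH_k}\kappa_k(a)e^{-itH_k}$.

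(2) Let $\rho$ be localized in $I$. There is an operator $H_k^\rho$, independent of $t$ and unitarily equivalent to $\frac1kL_0^\rho$, such that $\kappa_k(u_t^\rho)=e^{itH_k^\rho}e^{-itH_k}$.
\end{lem}

\begin{proof}
Let $g_t=\gamma_k^{-1}R_{t/k}\gamma_k$, where $R$ denotes rotation. The generator of this flow is $\partial_x$ on $(-k,k)$, which gives (1). By Lemma \ref{cocycle}, $u_t^\rho=z_\rho(g_t)$. Conjugating by $U(\gamma_k)$ gives (2), with $H_k^\rho=\frac1kz_\rho(\gamma_k)^*L_0^\rho z_\rho(\gamma_k)$.
\end{proof}

\begin{prop}\label{limit}
Every sequence $k\to\infty$ has a subsequence along which $\vp_k$ converges, in norm on each $\A(K)$ with $K$ bounded, to a state $\vp$ of $\fA$. This state is locally normal and satisfies the KMS condition for $\tau$ at inverse temperature $1$.
\end{prop}

\begin{proof}
Let $F(x)\partial_x$ be a vector field with compact support in $\R$, and let $k$ be large. Its image under $p_k$ is $\frac1kF(k\theta)\partial_\theta$, and the Schwarzian term is a fixed multiple of $k^{-2}\int F$. Only the mode $L_0$ contributes to the trace. So the expectation in $\vp_k$ of the corresponding generator is
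\[O(k^{-2})\left(1+\frac{\Tr(L_0e^{-L_0/k})}{Z(1/k)}\right),\]
which is bounded by Lemma \ref{energy}. Corollary \ref{compact} and a diagonal argument give the subsequence and the locally normal limit. The limit is $\tau$-invariant by Lemma \ref{transfer}(1).

Let $a,b$ be local. By Lemma \ref{transfer}(1) and the KMS property of Gibbs states, there are functions on the strip $0\le{\rm Im}\,w\le1$, holomorphic inside and bounded by $\|a\|\|b\|$, with the following property. For each real $t$ and all large $k$, their values at $t$ and $t+i$ are $\vp_k(a\tau_t(b))$ and $\vp_k(\tau_t(b)a)$. Dominated convergence in the Poisson formula gives the KMS condition for $\vp$. The limiting boundary values are continuous by local normality.
\end{proof}

Fix such a subsequence $(k_n)$ and its limit $\vp$. Let $\cR$ be the von Neumann algebra generated by $\fA$ in the GNS representation, with cyclic and separating vector $\xi_\vp$, and let $\cZ$ be its center. We regard each $\A(K)$ as a von Neumann subalgebra of $\cR$. The modular group of $\vp$ is $t\mapsto\tau_{-t}$, and $t\mapsto u_{-t}^\rho$ is a strongly continuous cocycle for it. Let $\vp_\rho$ be the weight on $\cR$, and $\nabla_\rho$ the positive operator, associated with this cocycle in Section \ref{weights}. Thus
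\begin{equation}\label{nabla}
\la a\xi_\vp,\nabla_\rho^{-it}a\xi_\vp\ra=\vp(a^*u_t^\rho\tau_t(a))\qquad(a\in\cR).
\end{equation}

\begin{lem}\label{fatou}
For every representation $\rho$,
\[\vp_\rho(1)\le\liminf_{n\to\infty}\frac{Z_\rho(1/k_n)}{Z(1/k_n)}.\]
\end{lem}

\begin{proof}
Let $(e_i)$ be an orthonormal basis with $H_ke_i=E_ie_i$. Let $\mu_k$ be the average, with weights $e^{-E_i}/Z(1/k)$, of the spectral measures of $H_k^\rho-E_i$ in the vectors $e_i$. This is a probability measure on $\R$. By Lemma \ref{transfer}(2), for fixed $t$ and large $k$,
\[\int e^{it\lambda}d\mu_k(\lambda)=\vp_k(u_t^\rho),\qquad\int e^{-\lambda}d\mu_k(\lambda)=\frac{\Tr\,e^{-H_k^\rho}}{Z(1/k)}=\frac{Z_\rho(1/k)}{Z(1/k)}.\]
Let $\mu$ be the spectral measure of $-\log\nabla_\rho$ in $\xi_\vp$. By (\ref{nabla}) and (\ref{spatial}), its Fourier transform is $\vp(u_t^\rho)$, and $\int e^{-\lambda}d\mu=\vp_\rho(1)$. By L\'evy's theorem, $\mu_{k_n}\to\mu$ weakly. The lemma follows because $e^{-\lambda}$ is continuous and nonnegative.
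\end{proof}

\section{The construction of a dimension function and the case of finite index}\label{finite}

The state $\vp$ need not be a factor state, so our dimension function takes values in the center. Write $\cZ=L^\infty(X,\nu)$, where $\nu$ is the probability measure given by $\vp$. If $\vp_\rho(1)<\infty$, define $D_\rho\in L^1(X,\nu)$ by
\[\vp_\rho(z)=\vp(D_\rho z)\qquad(z\in\cZ).\]
Since $\vp_\rho$ is faithful, $D_\rho>0$ almost everywhere.

\begin{prop}\label{dimension}
Let $z\in\cZ$ be positive.

(1) The number $\vp_\rho(z)$ depends only on the equivalence class of $\rho$, and is additive under finite direct sums.

(2) If $\vp_\rho(1)$ and $\vp_\sigma(1)$ are finite, then $\vp_{\rho\sigma}(z)=\vp(D_\rho D_\sigma z)$.
\end{prop}

\begin{proof}
Let $v\in\Hom(\sigma,\rho)$ be an isometry. Then $vu_t^\sigma=u_t^\rho\tau_t(v)$, so $v\nabla_\sigma^{it}=\nabla_\rho^{it}v$. Applying (\ref{spatial}) to $vz^{1/2}$ gives $\vp_\rho(vv^*z)=\vp_\sigma(z)$. This proves (1).

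For local $a$, put $m_T(a)=\frac1T\int_T^{2T}\tau_t(a)\,dt$. By the mean ergodic theorem, $m_T(a)$ converges strongly to $\mathcal E(a)$, where $\mathcal E$ is the $\vp$-preserving conditional expectation onto the centralizer of $\vp$. By locality $\mathcal E(a)$ is central, so $\mathcal E(\cR)=\cZ$. For large $T$ we have $\rho(m_T(a))=m_T(a)$.

By (\ref{u-rules}), the modular group of $\vp_\rho$ sends $\rho(a)$ to $\rho(\tau_{-t}(a))$. So $\vp_\rho\circ\rho$ is $\tau$-invariant, and for local $a$,
\[\vp_\rho(\rho(a))=\lim_{T\to\infty}\vp_\rho(m_T(a))=\vp_\rho(\mathcal E(a))=\vp(D_\rho a).\]
Both $\vp_\rho$ and $\vp'=\vp(D_\rho\,\cdot)$ are faithful and normal on $\cR$. By uniqueness of the GNS construction, $\rho$ extends to a normal injective endomorphism of $\cR$. This extension fixes each $\mathcal E(a)=\lim m_T(a)$, and so it is the identity on $\cZ$.

The subalgebra $\rho(\cR)$ is invariant under the modular group of $\vp_\rho$. By Takesaki's theorem, there is a $\vp_\rho$-preserving normal faithful conditional expectation $E_\rho$ onto it. With $\Psi=\rho^{-1}E_\rho$, we have $\vp_\rho=\vp'\circ\Psi$. Let $\psi$ be the weight $\vp_\sigma(D_\rho\,\cdot)$. As $D_\rho$ is central, $(D\psi:D\vp')_t=u^\sigma_{-t}$. The chain rule and (\ref{u-rules}) now give
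\[(D(\psi\circ\Psi):D\vp)_t=\rho(u_{-t}^\sigma)\,u_{-t}^\rho=u_{-t}^{\rho\sigma}.\]
Hence $\vp_{\rho\sigma}=\psi\circ\Psi$. Evaluating at $z$ proves (2).
\end{proof}

We need the following amenability theorem of Longo and Roberts \cite[Theorem 5.31]{LR}. In a $C^*$-tensor category with duals, a simple unit and a unitary braiding, the fusion matrix $m^\pi=(\dim\Hom(\alpha,\pi\alpha'))_{\alpha,\alpha'}$ of any object $\pi$ has norm $d(\pi)$, as an operator on the $\ell^2$ space of the irreducible classes.

\begin{thm}\label{finite-thm}
If $d(\rho)<\infty$, then $Z_\rho(\beta)/Z(\beta)\to d(\rho)$ as $\beta\to0^+$.
\end{thm}

\begin{proof}
Choose $k_n\to\infty$ along which $Z_\rho(1/k)/Z(1/k)$ tends to its lower limit $\ell$, and pass to a subsequence as in Proposition \ref{limit}. Consider the tensor category generated by $\pi=\rho\oplus\br$, with subobjects and finite direct sums. It has countably many irreducible classes. By Lemma \ref{fatou} and Theorem \ref{upper-thm}, $\vp_\alpha(1)$ is finite for all its objects $\alpha$.

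By Proposition \ref{dimension}, at almost every point of $X$ the numbers $D_\alpha$ form a strictly positive eigenvector of $m^\pi$, with eigenvalue $D_\pi$. The matrix $m^\pi$ is symmetric with nonnegative entries. By the Schur test and amenability,
\[D_\pi\ge\|m^\pi\|=d(\pi)=2d(\rho)\qquad\mbox{almost everywhere}.\]
Since $Z_\pi=2Z_\rho$, Lemma \ref{fatou} gives $2\ell\ge\vp_\pi(1)\ge2d(\rho)$. Together with Theorem \ref{upper-thm}, this proves the theorem.
\end{proof}

\section{Recovering finite index from the growth of the character}\label{infinite}

It remains to show that if $Z_\rho/Z$ is bounded along some sequence $\beta\to0$, then $\rho$ has finite index. We show in turn that $L_0^{\rho\br}$ has compact resolvent, that $\rho\br$ contains the vacuum, and that $\rho$ has a dual. We keep the notation of Section \ref{cover}.

\begin{lem}\label{resolvent}
If $\vp_\sigma(z)<\infty$ for some nonzero projection $z\in\cZ$, then $L_0^\sigma$ has compact resolvent.
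\end{lem}

\begin{proof}
Replacing $\cR$ by $z\cR$, and dividing $\vp$ and all its weights by $\vp(z)$, we may assume that $z=1$. Suppose that the conclusion fails. Then there are orthonormal smooth vectors $\xi_n\in\H$ with $\la\xi_n,L_0^\sigma\xi_n\ra\le E_0$ for some $E_0$. We first replace them by local operators.

For $f\in\mathcal S$ supported near $\infty$, we have $T(f)=T_\sigma(f)$. This is at most a multiple of $1+L_0^\sigma$, by (\ref{QEI}) applied to $1+\max f-f$. By Corollary \ref{compact}, the states $\omega_{\xi_n}$ are norm-precompact on the algebra of an interval around $\infty$. Because the algebras around a point have trivial intersection, any normal state approaches $\omega$ in norm on $\A(K)$ as $K$ shrinks to that point. The convergence is uniform on precompact sets. So, for $\epsilon=1/40$, there is an interval $K\ni\infty$ with $\|(\omega_{\xi_n}-\omega)|_{\A(K)}\|\le\epsilon^2$ for all $n$.

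Apply the Powers--St{\o}rmer inequality in the standard form of $(\A(K),\Omega)$. We obtain partial isometries $y_n\in\A(K')$ with $\|y_n\Omega-\xi_n\|\le\epsilon$. Passing to a subsequence, let $y$ be their weak limit; then $\|y\Omega\|\le\epsilon$. The operators $a_n=y_n-y\in\A(K')$ satisfy
\[\|a_n\|\le2,\qquad a_n\to0\ \mbox{weakly},\qquad\|a_n\Omega-\xi_n\|\le2\epsilon .\]
The generator of $U_\sigma(\tau_t)$ lies between $0$ and $2L_0^\sigma$. Thus $|1-\la\xi_n,U_\sigma(\tau_t)\xi_n\ra|\le2E_0|t|$, and there is $t_0>0$ with
\begin{equation}\label{tight}
{\rm Re}\;\omega(a_n^*u_t^\sigma\tau_t(a_n))={\rm Re}\,\la a_n\Omega,U_\sigma(\tau_t)a_n\Omega\ra\ge\tfrac34\qquad(|t|\le t_0,\ n\ge1).
\end{equation}

The operators on the left of (\ref{tight}) have norm at most $4$ and are localized in one bounded interval. Conjugate $\sigma$ and the $a_n$ by a dilation $\Lambda_{-r}$, and replace $t_0$ by $e^{-r}t_0$. This preserves (\ref{tight}). It preserves the class of $\sigma$, and hence $\vp_\sigma(1)$. For large $r$, the interval becomes so small that $\|\vp-\omega\|\le1/16$ on its algebra. By (\ref{nabla}),
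\[{\rm Re}\,\la a_n\xi_\vp,\nabla_\sigma^{-it}a_n\xi_\vp\ra\ge\tfrac12\qquad(|t|\le t_0).\]
Let $R=16/t_0$, and let $Q$ be the spectral projection of $\log\nabla_\sigma$ for $[-R,R]$. The mean of $e^{it\lambda}$ over $|t|\le t_0$ has modulus at most $1/16$ when $|\lambda|>R$. Averaging over $t$ therefore gives
\begin{equation}\label{low}
\|Qa_n\xi_\vp\|\ge\tfrac12\qquad\mbox{for all $n$}.
\end{equation}

By the split property, all the $a_n$ lie in a type I factor contained in a local algebra. Let $e$ be a finite rank projection of this factor, and write $a_n=ea_ne+a_n(1-e)+(1-e)a_ne$. Using (\ref{spatial}) for the last term, we get
\[\|Qa_n\xi_\vp\|\le\|ea_ne\|+2\vp(1-e)^{1/2}+2e^{R/2}\vp_\sigma(1-e)^{1/2}.\]
Since $\vp$ and $\vp_\sigma$ are finite and normal, we can choose $e$ so that the last two terms add up to less than $1/4$. The first term tends to $0$, because $a_n\to0$ weakly. This contradicts (\ref{low}).
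\end{proof}

\begin{lem}\label{vacuum}
Let $\rho$ be localized in $I\Subset I_+$. If $L_0^{\rho\br}$ has compact resolvent, then $\rho\br$ contains the vacuum representation.
\end{lem}

\begin{proof}
Put $\sigma=\rho\br$. Suppose that $U_\sigma$ has a M\"obius invariant unit vector $\zeta$. Its state is locally normal and M\"obius invariant, so it equals $\omega$ on each $\A(K)$. Then $a\Omega\mapsto\sigma(a)\zeta$, for $a\in\A(K)$, is an isometry. It is independent of $K$ by the Reeh--Schlieder property, and so it embeds the vacuum representation in $\sigma$.

Assume therefore that there is no invariant vector. Then $U_\sigma(\delta_{-s})\to0$ weakly as $s\to\infty$. Indeed, in a positive energy representation without invariant vectors, the generator of a hyperbolic flow has absolutely continuous spectrum. We claim that
\begin{equation}\label{escape}
\|a^*U_\rho(\delta_{-s})\eta\|\to0\qquad\mbox{for $\eta\in\H$ and $a\in M$ with $\omega_\rho(aa^*)<\infty$}.
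\end{equation}
By density, we may take $\eta=\Delta_\rho^{1/2}b\Omega$ with $b\in M$ and $\omega_\rho(bb^*)<\infty$. Put $\eta_s=U_\rho(\delta_{-s})\eta$ and $b_s=z_\rho(\delta_s)\delta_s(b)\in M$. Then $b_s\Omega=U_\rho(\delta_s)b\Omega$, so $\eta_s=\Delta_\rho^{1/2}b_s\Omega$ by (\ref{BDL}). With $\tilde a=J\Delta_\rho^{1/2}a\Omega$, equation (\ref{flip}) reads $a^*\eta_s=Jb_s^*J\tilde a$. Hence
\[\|a^*\eta_s\|^2=\la Jb_sJ\,\eta_s,a\tilde a\ra .\]
Now $Jb_sJ=z_{\br}(\delta_{-s})\,\delta_{-s}(JbJ)$, and $\rho$ is the identity on $M'$. By covariance and (\ref{product}),
\[Jb_sJ\,\eta_s=z_{\br}(\delta_{-s})U_\rho(\delta_{-s})JbJ\eta=U_\sigma(\delta_{-s})JbJ\eta .\]
This tends weakly to $0$, which proves (\ref{escape}).

Now let $\eta$ be a smooth unit vector for $L_0^\rho$, and again put $\eta_s=U_\rho(\delta_{-s})\eta$. We have $\|a^*\eta_s^\natural\|=\|a^*\eta_s\|$, and the ranges of the operators $a$ in (\ref{escape}) span a dense subspace. So $\eta_s^\natural\to0$ weakly. On the other hand, if the support of $f$ avoids $\theta=-\pi/2$, then
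\[\la\eta_s,T_\rho(f)\eta_s\ra=\frac1{2\pi}\int f(\theta)\,\delta_s'(\theta)^2\,\la\eta,\Theta_\rho(\delta_s\theta)\eta\ra\,d\theta\longrightarrow0 .\]
By Lemma \ref{BD}, $\la\eta_s^\natural,L_0^\sigma\eta_s^\natural\ra$ is bounded. Since $L_0^\sigma$ has compact resolvent, the unit vectors $\eta_s^\natural$ form a precompact set. They cannot tend weakly to $0$, and we have a contradiction.
\end{proof}

The following lemma is of a familiar kind (cf.\ \cite{DHR}, \cite{BCL}). We include a proof because we know only that $\rho$ is irreducible on the whole circle, and not that it is irreducible on a local algebra.

\begin{lem}\label{statistics}
Let $\rho$ be irreducible and localized in $I\Subset I_+$. If $\rho\br$ contains the vacuum representation, then $d(\rho)<\infty$.
\end{lem}

\begin{proof}
As $\rho$ and $\br$ have disjoint localizations, they commute. Let $r\in\Hom(\id,\br\rho)$ be an isometry, and put $\bar r=\varepsilon(\rho,\br)^*r$. By naturality of the braiding, $\br(\varepsilon(\rho,\rho))\,\varepsilon(\rho,\br)\rho(r)=r$. Thus
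\[\lambda=r^*\br(\varepsilon(\rho,\rho))\,r=\rho(r)^*\bar r\in\End(\rho)=\C .\]
For large $t$, the unitary $u_t^{\rho*}$ transports $\rho$ to the right of $I$, so $\varepsilon(\rho,\rho)=u_t^\rho\rho(u_t^{\rho*})$. It follows that $r^*\br(u_t^\rho)r=\lambda u_t^\rho$. Take the vacuum expectation, and use (\ref{product}) and the invariance of $r\Omega$ under $U_{\br\rho}(\tau_t)$. We obtain
\[\la r\Omega,U_{\br}(\tau_{-t})r\Omega\ra=\lambda\,\omega(u_t^\rho)\qquad\mbox{for all large $t$}.\]
By positivity of the energy, the left side is the boundary value of a bounded holomorphic function on a half-plane. It equals $1$ at $t=0$, so it cannot vanish for all large $t$. Hence $\lambda\ne0$.

After rescaling $\bar r$, one conjugate equation holds. The other composite $r^*\br(\bar r)$ is then a nonzero idempotent in $\End(\br)=\C$, so it equals $1$. Thus $\rho$ has a dual.
\end{proof}

We can now prove the formula in general.

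\begin{thm}\label{main}
Let $\A$ be a conformal net, and let $\rho$ be any representation of $\A$. Then
\[\lim_{\beta\to0^+}\frac{Z_\rho(\beta)}{Z(\beta)}=\sup_{\beta>0}\frac{Z_\rho(\beta)}{Z(\beta)}=d(\rho)\qquad\mbox{in $[1,\infty]$}.\]
\end{thm}

\begin{proof}
By Theorems \ref{upper-thm} and \ref{finite-thm}, it suffices to show that $d(\rho)<\infty$ whenever
\[\ell=\liminf_{\beta\to0^+}Z_\rho(\beta)/Z(\beta)<\infty .\]

First let $\rho$ be irreducible, and localize it in $I\Subset I_+$. Choose $\vp$ as in Proposition \ref{limit}, along a sequence on which the ratio tends to $\ell$. By Lemma \ref{fatou}, $\vp_\rho(1)$ and $\vp_{\br}(1)$ are finite. Choose a nonzero projection $z\in\cZ$ on which $D_\rho D_{\br}$ is bounded. By Proposition \ref{dimension}(2), $\vp_{\rho\br}(z)<\infty$. Lemmas \ref{resolvent}, \ref{vacuum} and \ref{statistics} now give $d(\rho)<\infty$.

In general, $\ell<\infty$ implies that $L_0^\rho$ has compact resolvent. The commutant of $\rho$ preserves its finite-dimensional eigenspaces, so $\rho$ is a direct sum of irreducible representations $\rho_i$. Each $\rho_i$ has finite index by the previous paragraph. Theorem \ref{finite-thm} and Fatou's lemma give $d(\rho)=\sum_id(\rho_i)\le\ell$.
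\end{proof}

We end with two consequences. By a {\it conformal subnet} of $\A$ we mean a covariant subnet $\mathcal B$ such that $U(\gamma)\in\mathcal B(I)$ whenever $\gamma$ is supported in $I$.

\begin{cor}\label{subnet-cor}
Let $\mathcal B\subset\A$ be a conformal subnet, and let $Z_{\mathcal B}$ and $Z_\A$ be the vacuum characters. Then
\[[\A(I):\mathcal B(I)]=\lim_{\beta\to0^+}\frac{Z_\A(\beta)}{Z_{\mathcal B}(\beta)}.\]
In particular, the index is finite if and only if $Z_\A/Z_{\mathcal B}$ is bounded along some sequence $\beta\to0^+$.
\end{cor}

\begin{proof}
The space $\H$ is a representation of $\mathcal B$ with character $Z_\A$. The inclusions $\mathcal B(I)\subset\A(I)=\A(I')'\subset\mathcal B(I')'$ show that its dimension is $[\A(I):\mathcal B(I)]$. Now apply Theorem \ref{main} to $\mathcal B$.
\end{proof}

Let $V$ be the unitary vertex operator algebra of finite energy vectors of $\A$, constructed in \cite[Theorem A]{HT1}. By \cite[Theorem C]{HT1}, if $L_0^\rho$ has discrete spectrum with finite multiplicities, then the finite energy vectors of $\rho$ form a unitary $V$-module $M_\rho$. Write $\dim_qM_\rho=\Tr\,q^{L_0^\rho-c/24}$. Theorems \ref{upper-thm} and \ref{main}, together with Jones' restriction on the values of the index, give the following.

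\begin{cor}
Every representation $\rho$ of finite index gives a unitary $V$-module $M_\rho$ with finite-dimensional weight spaces, and
\[\dim_qM_\rho\le d(\rho)\dim_qV<\infty\qquad(0<q<1).\]
Whenever $M_\rho$ is defined, its quantum dimension $\lim_{q\to1^-}\dim_qM_\rho/\dim_qV$ exists and equals $d(\rho)$. It therefore belongs to $\{2\cos(\pi/n)\mid n\ge3\}\cup[2,\infty]$.
\end{cor}

\begin{thebibliography}{CKLW}

\bibitem[BDM]{BDM} K. Barron, C. Dong and G. Mason, Twisted sectors for tensor product vertex operator algebras associated to permutation groups, {\em Comm. Math. Phys.} {\bf 227} (2002).

\bibitem[BV]{BV} K. Barron and N. Vander Werf, Permutation-twisted modules for even order cycles acting on tensor product vertex operator superalgebras, {\em Internat. J. Math.} {\bf 25} (2014).

\bibitem[BCL]{BCL} P. Bertozzini, R. Conti and R. Longo, Covariant sectors with infinite dimension and positivity of the energy, {\em Comm. Math. Phys.} {\bf 193} (1998).

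\bibitem[BDL]{BDL} D. Buchholz, C. D'Antoni and R. Longo, Nuclearity and thermal states in conformal field theory, {\em Comm. Math. Phys.} {\bf 270} (2007).

\bibitem[CLTW]{CLTW} P. Camassa, R. Longo, Y. Tanimoto and M. Weiner, Thermal states in conformal QFT I, II, {\em Comm. Math. Phys.} {\bf 309}, {\bf 315} (2012).

\bibitem[Ca]{Ca} S. Carpi, On the representation theory of Virasoro nets, {\em Comm. Math. Phys.} {\bf 244} (2004).

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, {\em Mem. Amer. Math. Soc.} {\bf 254} (2018).

\bibitem[Ci]{Ci} F. Cipriani, Dirichlet forms and Markovian semigroups on standard forms of von Neumann algebras, {\em J. Funct. Anal.} {\bf 147} (1997).

\bibitem[DFK]{DFK} C. D'Antoni, K. Fredenhagen and S. K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, {\em Lett. Math. Phys.} {\bf 67} (2004).

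\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, {\em Trans. Amer. Math. Soc.} {\bf 365} (2013).

\bibitem[DHR]{DHR} S. Doplicher, R. Haag and J. Roberts, Local observables and particle statistics I, {\em Comm. Math. Phys.} {\bf 23} (1971).

\bibitem[FH]{FH} C. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, {\em Rev. Math. Phys.} {\bf 17} (2005).

\bibitem[GL]{GL} D. Guido and R. Longo, The conformal spin and statistics theorem, {\em Comm. Math. Phys.} {\bf 181} (1996).

\bibitem[He]{He} A. Henriques, Loop groups and diffeomorphism groups of the circle as colimits, {\em Comm. Math. Phys.} {\bf 366} (2019).

\bibitem[HT1]{HT1} A. Henriques and J. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.

\bibitem[HT2]{HT2} A. Henriques and J. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

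\bibitem[Ja]{Ja} C. Jarzynski, Nonequilibrium equality for free energy differences, {\em Phys. Rev. Lett.} {\bf 78} (1997).

\bibitem[KW]{KW} V. Kac and M. Wakimoto, Modular and conformal invariance constraints in representation theory of affine algebras, {\em Adv. Math.} {\bf 70} (1988).

\bibitem[KL]{KL} Y. Kawahigashi and R. Longo, Noncommutative spectral invariants and black hole entropy, {\em Comm. Math. Phys.} {\bf 257} (2005).

\bibitem[Lo1]{Lo1} R. Longo, An analogue of the Kac--Wakimoto formula and black hole conditional entropy, {\em Comm. Math. Phys.} {\bf 186} (1997).

\bibitem[Lo2]{Lo2} R. Longo, Notes for a quantum index theorem, {\em Comm. Math. Phys.} {\bf 222} (2001).

\bibitem[LR]{LR} R. Longo and J. Roberts, A theory of dimension, {\em $K$-Theory} {\bf 11} (1997).

\bibitem[LX]{LX} R. Longo and F. Xu, Topological sectors and a dichotomy in conformal field theory, {\em Comm. Math. Phys.} {\bf 251} (2004).

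\bibitem[MTW]{MTW} V. Morinelli, Y. Tanimoto and M. Weiner, Conformal covariance and the split property, {\em Comm. Math. Phys.} {\bf 357} (2018).

\bibitem[OA]{OA} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint (2026), github.com/openai/math.

\bibitem[Re]{Re} K.-H. Rehren, A new view of the Virasoro algebra, {\em Lett. Math. Phys.} {\bf 30} (1994).

\bibitem[Ta]{Ta} M. Takesaki, {\em Theory of Operator Algebras II}, Springer, 2003.

\bibitem[Te]{Te} M. Terp, {\em $L^p$ spaces associated with von Neumann algebras}, notes, University of Copenhagen, 1981.

\bibitem[We]{We} M. Weiner, Conformal covariance and positivity of energy in charged sectors, {\em Comm. Math. Phys.} {\bf 265} (2006).

\bibitem[Xu]{Xu} F. Xu, Mutual information and the global index for conformal nets, arXiv:2612.01718.

\bibitem[Ze]{Ze} C. Zellner, On the existence of regular vectors, in {\em Representation Theory: Current Trends and Perspectives}, European Mathematical Society, 2017.

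\end{thebibliography}

\end{document}
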